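\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem*{nonumbertheorem}{Theorem}
\newtheorem*{nonumbercorollary}{Corollary}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}\newcommand{\Q}{\mathbb{Q}}\newcommand{\R}{\mathbb{R}}
\newcommand{\s}{\mathbb{S}}
\newcommand{\CP}{\mathbb{C}\mathrm{P}}\newcommand{\HP}{\mathbb{H}\mathrm{P}}
\newcommand{\ft}{\mathfrak{t}}\newcommand{\fs}{\mathfrak{s}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\ep}{\varepsilon}
\DeclareMathOperator{\rk}{rank}
\DeclareMathOperator{\spn}{span}

\title{Positive curvature and torus symmetry in small degrees}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

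\begin{abstract}
We determine the topology in small degrees of positively curved manifolds with torus symmetry, with no restriction on the dimension, the Betti numbers, or the isotropy groups. A closed, simply connected, even-dimensional manifold with positive sectional curvature and $T^d$ symmetry, $d\geq 9$, has the cohomology ring of a sphere or a complex or quaternionic projective space through degree $d-4$, and the same homotopy groups through degree $d-5$. This holds over the integers, except that $2$ is inverted when the model is a projective space with even Euler characteristic. If the odd cohomology vanishes, the classification extends to all degrees. In odd dimensions, the Betti numbers vanish in positive degrees up to $d-5$.
\end{abstract}

\maketitle

\section*{Introduction}

A central aim of the Grove symmetry program is to show that a positively curved manifold with a large isometric torus action resembles a rank one symmetric space. The classifications of Grove and Searle \cite{GS} and Wilking \cite{Wil} achieve this when the rank of the torus is at least a fixed fraction of the dimension. Amann and Kennard \cite{AK} lowered the rank in dimensions $10$ through $16$, and in return settled for the Euler characteristic and the first few homology groups. The following is typical of their results.

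\begin{nonumbertheorem}[Amann--Kennard, 2015]
A closed, simply connected, positively curved $14$--manifold with $T^4$ symmetry either is $3$--connected with Euler characteristic two or has the integral homology of $\CP^7$.
\end{nonumbertheorem}

Their calculation in dimension $10$ was completed by Krishnan and Wiemeler \cite{KW}. Since \cite{AK}, it has been discovered that a torus of \emph{constant} rank constrains its fixed-point set in every dimension. Kennard, Wiemeler, and Wilking \cite{KWW1} computed the rational cohomology of the fixed-point components of $T^5$, and the rank was lowered to four by Nienhaus \cite{Nie} and to three by Nienhaus and Wulle \cite{NW}. The known conclusions about the cohomology of the manifold itself need a further hypothesis: either its odd Betti numbers vanish \cite{KWW1,Nie}, or the isotropy groups near a fixed point have an odd number of components \cite{KWW2}. These conclusions are also only rational.

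In this article, we prove that statements like those in \cite{AK} hold in all dimensions, with a torus of constant rank and no further hypothesis, in a range of degrees that grows with the rank.

\begin{nonumbertheorem}[Theorem \ref{thm:even}]
Let $M^n$ be a closed, simply connected, even-dimensional Riemannian manifold with positive sectional curvature and $T^d$ symmetry, where $d\geq 9$. There exists $\bar M\in\{\s^n,\CP^{n/2},\HP^{n/4}\}$ with $\chi(M)=\chi(\bar M)$ such that the following hold, where $\Lambda=\Z$ if $\bar M=\s^n$ or $\chi(\bar M)$ is odd, and $\Lambda=\Z[\frac12]$ otherwise.
\begin{enumerate}
\item There is an injective ring homomorphism $H^*(\bar M;\Lambda)\to H^*(M;\Lambda)$ that is bijective in degrees $i\leq d-4$ and $i\geq n-d+4$.
\item $\pi_i(M)\otimes\Lambda\cong\pi_i(\bar M)\otimes\Lambda$ for $i\leq d-5$.
\item Every fixed-point component of a subtorus of rank at least three has the $\Lambda$--cohomology ring of a sphere or a complex or quaternionic projective space.
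\end{enumerate}
\end{nonumbertheorem}

For example, $M$ is $(d-4)$--connected if $\chi(M)=2$. Note that $\Lambda=\Z$ whenever $n$ is divisible by eight. Since the homomorphism in (1) reaches the top degree, we also obtain a homotopy classification for manifolds without odd cohomology.

\begin{nonumbercorollary}[Corollary \ref{cor:even}]
If in addition $H^{\mathrm{odd}}(M;\Z)=0$, then $H^*(M;\Lambda)\cong H^*(\bar M;\Lambda)$. When $\Lambda=\Z$, it follows that $M$ is homeomorphic to $\s^n$, homotopy equivalent to $\CP^{n/2}$, or an integral cohomology $\HP^{n/4}$.
\end{nonumbercorollary}

In odd dimensions, our result is rational.

\begin{nonumbertheorem}[Theorem \ref{thm:odd}]
If $M$ is a closed, connected, odd-dimensional Riemannian manifold with positive sectional curvature and $T^d$ symmetry, then $b_i(M)=0$ for $0<i\leq d-5$.
\end{nonumbertheorem}

In particular, a simply connected, odd-dimensional, positively curved manifold with $T^7$ symmetry has finite second homotopy group. By Fang--Rong \cite{FR} and Petrunin--Tuschmann \cite{PT}, only finitely many diffeomorphism types of such manifolds occur for a given dimension and pinching.

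The closest earlier result in small degrees is due to Kennard \cite{Ken}. He showed that symmetry rank $2\log_2 n+\frac c2-1$ makes the rational cohomology four-periodic up to degree $c$. This reaches higher degrees than our theorems once $d$ exceeds roughly $4\log_2 n$, but it says nothing for fixed $d$ and large $n$, and nothing about torsion. We leave two questions open. Our method does not reach the cohomology between degrees $d-4$ and $n-d+4$, and we do not know whether inverting $2$ is ever necessary.

The proofs draw on three sources. The first is the theorem of Berger \cite{Ber} and Sugahara \cite{Sug} on zeros of Killing fields. With a torus of constant rank, all fixed-point sets may be too small for Wilking's connectedness lemma to say anything about $M$. We replace it by a version of Berger's argument in which the Killing field is allowed to vary (Lemma \ref{lem:Killing}). The outcome is analogous to Sommese's Lefschetz theorem for ample vector bundles \cite{Som}. It allows us to assemble the cohomology of $M$ in small degrees from that of the fixed-point sets of circles (Section \ref{sec:gluing}).

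The second source is \cite{KWW1,Nie,NW}. We use the rational cohomology of fixed-point components as an input, along with the splitting theorem of \cite{KWW1}. The linear models of Section \ref{sec:model} follow the approach of \cite{KWW1} and Hsiang--Su \cite{HS}, but here the action is not assumed to be equivariantly formal. The last step in Section \ref{sec:torsion} is a mod $p$ version of the localization argument in \cite{NW}.

The third source is work of Petrie \cite{Pet} and Dessai--Wilking \cite{DW} on torus actions on cohomology projective spaces. In that spirit, Section \ref{sec:weights} computes the isotropy weights and the Pontryagin classes of the fixed-point components. An integrality theorem then gives the control of denominators needed to pass from $\Q$ to $\Z$.

\tableofcontents

\section{Preliminaries}\label{sec:prelim}

Throughout, $M^n$ is a closed, connected, oriented Riemannian manifold with positive sectional curvature, and $T$ is a torus of rank $d$ acting effectively and isometrically. We identify $X\in\ft$ with its Killing field and write $N^X$ for its zero set in $N$. A weight $\alpha\in\ft^*$ is normalized so that $\exp X$ acts by $e^{2\pi i\alpha(X)}$.

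A \emph{face} is a component $N$ of the fixed-point set of a closed subgroup of $T$. It is $T$--invariant, totally geodesic, orientable, and of even codimension \cite[Section 1]{KWW1}. Let $T_N$ be the kernel of the action on $N$, with Lie algebra $\ft_N$. The \emph{corank} of $N$ is $\dim T_N$, and its \emph{rank} is $d-\dim T_N$. A \emph{toral face} of $N$ is a component of $N^X$ for some $X\in \ft$. The normal weights of a toral face $V$ in $N$ span $(\ft_V/\ft_N)^*$. Hence, if $V\neq N$, then $V$ lies in a toral face of rank one higher.

\begin{theorem}[\cite{Nie}, \cite{NW}]\label{thm:NNW}
A fixed-point component of an effective, isometric $T^4$--action on a closed, oriented, positively curved manifold has the rational cohomology ring of a sphere or a complex or quaternionic projective space. For $T^3$, the only further possibility is $\s^2\times\HP^h$.
\end{theorem}

\begin{lemma}\label{lem:corank}
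The conclusion for $T^4$ holds for all faces of corank at least four, and the conclusion for $T^3$ holds for all faces of corank three.
\end{lemma}

\begin{proof}
Let $V$ be a face and $H=T_V$. Choose characters of $H$ in the normal space of $V$ whose differentials form a basis of $\ft_V^*$. Their common kernel $\Gamma$ is finite, and $H=\Gamma H^0$. The torus $H^0$ acts almost effectively on the component of $M^\Gamma$ containing $V$, and $V$ is a component of its fixed-point set. Apply Theorem \ref{thm:NNW} to a generic subtorus.
\end{proof}

From now until Section \ref{sec:odd}, \emph{we assume that $n$ is even and $d\geq 9$}. Faces are then simply connected by Synge's theorem, and they contain fixed points by Berger's theorem. Faces of rank zero and one are called \emph{vertices} and \emph{edges}. The Euler characteristic of a face is the sum of those of its vertices, and these are positive by Lemma \ref{lem:corank}.

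A face $V$ of positive dimension has $\chi(V)\geq2$ and $\dim V\geq 2\rk V$. Its \emph{degree} is
\[k(V)=\dim V/(\chi(V)-1).\]
We call $V$ \emph{complex} if $k(V)=2$, \emph{quaternionic} if $k(V)=4$, and \emph{spherical} if $\chi(V)=2$. Its \emph{model} $\bar V$ is then the complex projective space, quaternionic projective space, or sphere of the same dimension.

We next collect consequences of the localization theorem (see \cite[Chapter VII]{Bre}, \cite{Hsi}). Equivariant cohomology has real coefficients unless stated otherwise. Suppose $V$ is a face with the rational cohomology of $\CP^h$ or $\HP^h$, $h\geq1$. Let $k=k(V)$, and let $u\in H^k_T(V)$ lift a generator. Its value $u_F$ at a point of a vertex $F$ is a polynomial of degree $k/2$ on $\ft$. Let $V'$ be the component of $V^X$ containing $F$.

\begin{enumerate}
\item[(L1)] A vertex $F'$ lies in $V'$ if and only if $u_{F}(X)=u_{F'}(X)$. For $F'\neq F$, the difference $u_{F'}-u_F$ is a product of non-zero rational linear forms and a non-zero constant.
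\item[(L2)] If $\dim V'>0$, then either $k(V')=k$ and $u$ restricts to a lift of a generator, or $k=4$ and $V'$ is complex. In the second case,
\[u|_{V'}=u_F+\ep v+bv^2,\]
where $v$ lifts a generator of $H^2(V')$, $v_F=0$, $b\in\R$, and $\ep\in\ft^*$ satisfies $\ep(X)\neq0$. Thus, for the other vertices $F'$ of $V'$,
\begin{equation}\label{eqn:factor}
u_{F'}-u_F=v_{F'}(\ep+bv_{F'}),\qquad v_{F'}(X)=0.
\end{equation}
If $\dim F>0$, then $\ep$ is determined up to scale by $u|_F$, and we denote it by $\ep_F$.
\item[(L3)] Let $k=4$. If $V'$ contains a vertex $F'\neq F$, then $V'$ is quaternionic if and only if both factors of $u_{F'}-u_F$ vanish on $X$. If $F$ is complex, then $V'$ is quaternionic if and only if $\ep_F(X)=0$.
\item[(L4)] Each weight of $V$ at $F$ divides some non-zero $u_{F'}-u_F$ or is proportional to $\ep_F$.
\item[(L5)] Let $V''\subseteq V$ be any face of positive dimension and corank at least four. Then $V''$ is complex if $k=2$, and it is complex or quaternionic if $k=4$.
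\end{enumerate}

Here (L1) and (L2) hold because $H^*(V^X)$ is generated by the image of $u$. Applied to complex $X$, this shows that the zero set of $u_{F'}-u_F$ is a union of kernels of weights. For (L3), use (L2) and note that, if $V'$ is quaternionic, then $u-u_F$ is pulled back from $T/T_{V'}$. For (L4), consider the toral edge through $F$ defined by the weight. If it contains no second vertex, then $F$ is complex and the edge is quaternionic. For (L5), note that $V''$ contains two vertices or a vertex of positive dimension, so $u|_{V''}$ is not constant.

We also need the mod $p$ analogue of (L2).

\begin{theorem}[Smith, Bredon]\label{thm:Bredon}
If a face $V$ has the mod $p$ cohomology ring of its model, then so does every toral face $V'$ of $V$ of positive dimension. If $k(V')=k(V)=k$, then $H^k(V;\Z_p)\to H^k(V';\Z_p)$ is an isomorphism.
\end{theorem}

This follows by applying Smith's theorem and \cite[Theorem VII.3.1]{Bre} successively to the subgroups $\Z_p\subseteq\Z_{p^2}\subseteq\cdots$ of a generic circle in $T_{V'}$. Here $\Z_p$ denotes $\Z/p\Z$, while $\Z_{(p)}$ will denote the localization of $\Z$ at $p$. Finally, we state two results used in Section \ref{sec:torsion}.

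\begin{theorem}[Splitting theorem, \cite{KWW1}]\label{thm:splitting}
Given a faithful real representation $E$ of $T^3$, there is a one-dimensional closed subgroup $H$ such that $T^3/H$ acts faithfully on $E^H$ with exactly two isomorphism types of non-trivial irreducible summands.
\end{theorem}

\begin{theorem}[Connectedness lemma, \cite{Wil}]\label{thm:connectedness}
If $N_1$ and $N_2$ are closed, totally geodesic submanifolds of codimensions $k_1\leq k_2$ in a closed, positively curved manifold $N$, then $N_1\cap N_2\to N_2$ is $(\dim N-k_1-k_2)$--connected.
\end{theorem}

\section{Killing field lemma}\label{sec:Killing}

Let $N$ be a face of rank $r\geq 2$. Choose a complement $\fs$ to $\ft_N$ in $\ft$ and a Euclidean norm $\|\cdot\|$ on it. Let $S\subseteq\fs$ be the unit sphere, and set
\[Z=\{(x,X)\in N\times S : X(x)=0\}.\]
The following lemma holds for all $n$ and $d$, and with any coefficients.

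\begin{lemma}[Killing field lemma]\label{lem:Killing}
We have $H^i(N\times S,Z)=0$ for $i\leq r-2$. In particular, $H^i(N)\to H^i(Z)$ is injective for $i\leq r-2$ and bijective for $i\leq r-3$.
\end{lemma}

\begin{proof}
Consider $f(x,X)=\frac12|X(x)|^2$ on $N\times S$. Let $(x,X)$ be a critical point with $f>0$, and let $(v,Y)\in T_xN\times T_XS$. Along the curve $\bigl(\exp_x(sv),(X+sY)/\|X+sY\|\bigr)$, we have at $s=0$ that
\begin{align*}
0=f'&=\langle\nabla_vX+Y,X\rangle,\\
f''&=|\nabla_vX+Y|^2-\langle R(X,v)v,X\rangle+2\langle\nabla_vY,X\rangle-\|Y\|^2|X|^2 .
\end{align*}
Here we used that $X$ is a Jacobi field along geodesics. Since $X$ and $Y$ are commuting Killing fields,
\[\langle\nabla_vY,X\rangle=-\langle\nabla_XY,v\rangle=-\langle\nabla_YX,v\rangle=\langle\nabla_vX,Y\rangle .\]
By the formula for $f'$, the map $(v,Y)\mapsto\nabla_vX+Y(x)$ sends $X(x)^\perp\times T_XS$ to $X(x)^\perp$. Its kernel has dimension at least $r-1$. For non-zero $(v,Y)$ in the kernel,
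\[f''=-\langle R(X,v)v,X\rangle-2|Y|^2-\|Y\|^2|X|^2<0 .\]
So every critical point outside $Z$ has index at least $r-1$.

Let $c>0$ be a regular value. Perturbing $f$ to a Morse function on $\{f\geq c\}$ preserves the index bound, so $H^i(N\times S,\{f\leq c\})=0$ for $i\leq r-2$. Let $c\to0$ through regular values and use the continuity of \v{C}ech cohomology.
\end{proof}

\begin{lemma}[Edge lemma]\label{lem:edge}
Any two distinct vertices of a face $N$ lie in a toral edge of $N$.
\end{lemma}

\begin{proof}
If $N$ has corank at least four, this follows from (L1), or from $\chi(N)=2$ if $N$ is a rational sphere. Otherwise $N$ has rank at least three, so $Z$ is connected. Hence the union of the proper toral faces of $N$ is connected. Two faces that meet share a vertex, so by induction on the rank any two vertices are joined by a chain of toral edges. Two consecutive edges lie in a toral face of rank at most two, where the lemma is known. The chain can therefore be shortened to one edge.
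\end{proof}

We will often use the following consequence. If $V$ is a toral face of $N$ and $F$ is a vertex of $N$, then $V\cup F$ lies in a toral face of $N$ of rank at most $\rk V+1$.

\section{Linear models}\label{sec:model}

In this section, we show that the toral faces of a face of large rank are arranged as in a linear action.

\begin{proposition}[Linear model]\label{pro:model}
Let $N$ be a face of rank at least six that is not spherical. There exist $k\in\{2,4\}$ and linear forms $a_F$ on $\ft/\ft_N$, one for each vertex $F$ of $N$, with the following properties. Let $X\in\ft$, and let $V$ be the component of $N^X$ containing $F$.
\begin{enumerate}
\item A vertex $F'$ lies in $V$ if and only if $a_F(X)=a_{F'}(X)$ when $k=2$, and if and only if $a_F(X)=\pm a_{F'}(X)$ when $k=4$.
\item $\dim V=4(\chi(V)-1)$ if $k=4$ and $a_F(X)=0$. Otherwise, $\dim V=2(\chi(V)-1)$.
\end{enumerate}
\end{proposition}

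Taking $X=0$ shows that $k=k(N)$. It also follows that the $a_F$, or their differences if $k=2$, span $(\ft/\ft_N)^*$. We define the \emph{model weights} at $F$ as follows.
\begin{itemize}
\item For $k=2$, they are the $a_F-a_{F'}$ with $F'\neq F$, each with multiplicity $\chi(F')$.
\item For $k=4$, they are the $a_F-a_{F'}$ and $a_F+a_{F'}$ with $F'\neq F$, each with multiplicity $\chi(F')$. If $a_F\neq0$, we also include $2a_F$ with multiplicity $\chi(F)-1$.
\end{itemize}
The quaternionic case requires some linear algebra.

\begin{lemma}\label{lem:quadratic}
Let $\mathcal D$ be a set of real quadratic forms containing $0$, such that the difference of any two members is a product of two real linear forms. Suppose the factors of the non-zero members span a space of dimension at least four. Then either the members have a common linear factor, or there are a quadratic form $q$ and a sign $c$ such that every member equals $q+ca^2$ for some linear form $a$.
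\end{lemma}

\begin{proof}
Let $\Pi(D)$ be the span of the factors of $D$, so that $\dim \Pi(D)$ is the rank of $D$. Ranks add for forms whose spaces $\Pi$ meet trivially. Suppose first that all members have rank at most one. Two with different lines $\Pi$ have the same sign, since their difference is indefinite. Hence all have the same sign, and we are done.

Otherwise, $\Pi(D)$ meets $\Pi(D')$ whenever $D$ has rank two and $D'\neq0$. The planes $\Pi(D)$ thus meet pairwise and do not lie in a common three-dimensional space. So there are at least two of them, they share a line $\R\ell$, and the members of rank one are multiples of $\ell^2$. If $\ell$ is not a common factor, some member has the form $D_1=\kappa\ell^2+em^2$ with $\kappa e\neq0$ and $m\notin\R\ell$. If $\Pi(D)\neq\Pi(D_1)$, then $D-\kappa\ell^2$ has rank at most one, as otherwise $D-D_1$ has rank three. In particular, some member with a different plane has the same form as $D_1$, with the same $\kappa$. Using it in place of $D_1$, we see that $D-\kappa\ell^2$ has rank at most one for every $D\in \mathcal D$. The sign argument above completes the proof.
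\end{proof}

\begin{proof}[Proof of Proposition \ref{pro:model}]
We work equivariantly with respect to $T/T_N$. Call a toral face of $N$ \emph{small} if its rank is at most five. Small faces have corank at least four.

If $N$ had at most two vertices, they would lie in a small face of rank four. By (L4), that face would be a rational sphere, and so $\chi(N)=2$. Hence $N$ has at least three vertices.

If $N$ has a quaternionic toral face $V_0$ with $\rk V_0\leq3$ and $\chi(V_0)\geq3$, fix one and set $k=4$. Otherwise set $k=2$, and let $V_0$ be a toral face of rank at most two with at least three vertices. Every small face $V\supseteq V_0$ has degree $k$. For $k=4$, this follows from (L2). For $k=2$, a quaternionic $V$ would contain, by (L3), a quaternionic toral face of rank at most two with two vertices. Adding a third vertex would contradict the choice of $k$.

Fix a lift $u\in H^k_T(V_0)$ of a generator. By (L2), it extends uniquely to each small face containing $V_0$. Each vertex $F$ lies with $V_0$ in a toral face of rank at most $\rk V_0+1$, and any two such faces lie in a common small face. Hence $u|_F$ is well defined. Every toral edge also lies with $V_0$ in a small face. By (L1) and the edge lemma, $F$ and $F'$ lie in the same component of $N^X$ if and only if $u_F(X)=u_{F'}(X)$. If $k=2$, we set $a_F=u_F$, and (1) follows.

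Let $k=4$. Fix a vertex $F_0\subseteq V_0$, and consider the forms $u_F-u_{F_0}$. By (L4), their factors span a space of dimension at least five. Suppose they have a common factor $\ell$. Choose vertices with $u_{F_i}-u_{F_0}=\ell b_i$, $i=1,2$, such that $\ell,b_1,b_2$ are independent. In a small face containing $V_0\cup F_1\cup F_2$, the vertices $F_0,F_1,F_2$ lie in one edge fixed by $\ker\ell$. This edge is complex by (L3). Then \eqref{eqn:factor} gives $b_1,b_2\in\spn(\ell,\ep)$, a contradiction. By Lemma \ref{lem:quadratic}, we may therefore change the sign of $u$ and add a constant so that $u_F=a_F^2$ for all $F$. This proves (1).

Next we prove (2) when $V$ has rank at most one. Then $V$ lies in a small face containing $V_0$. The claim follows from (L2) if $k=2$, and from (L3) if $k=4$ and $V$ has two vertices. It is trivial if $V$ is a point. This leaves the case where $k=4$, $\dim F>0$, and $F$ is the only vertex of $V$. For $F'\neq F$, let $E_{F'}$ be the toral edge through $F$ and $F'$ fixed by $\ker(a_F-a_{F'})$.
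\begin{itemize}
\item If $F$ is quaternionic, then so are $V$ and all $E_{F'}$. If $a_F$ were non-zero, then $E_{F'}$ would be complex for $a_{F'}$ independent of $a_F$, by (L3). Hence $a_F=0$, and (2) holds.
\item If $F$ is complex, then $\ep_F\in\spn(a_F,a_{F'})$ for all $F'$. This follows from \eqref{eqn:factor} if $E_{F'}$ is complex, and from (L3) if it is quaternionic. Varying $F'$ shows that $\ep_F$ is a non-zero multiple of $a_F$, and (2) follows from (L3).
\end{itemize}

Finally, a direct count using (1) shows that the right-hand side of (2) equals $\dim F$ plus twice the number of model weights at $F$ vanishing on $X$. The left-hand side is given by the same expression in the actual weights. The case of rank at most one shows that each line in $\ft^*$ contains equally many weights and model weights. This proves (2) in general.
\end{proof}

\begin{corollary}\label{cor:corank3}
Every face of positive dimension has a model. A face of corank at least three has the rational cohomology ring of its model.
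\end{corollary}

\begin{proof}
By Lemma \ref{lem:corank} and Proposition \ref{pro:model}, we only need to exclude a face $N$ of corank three with the rational cohomology of $\s^2\times\HP^h$, $h\geq1$. Such a face has rank at least six and degree two. Let $z\in H^2_T(N)$ lift a generator of $H^2(N)$. This generator has square zero, so $z$ is constant on every small face containing $V_0$. After subtracting this constant, $z$ vanishes on all vertices. Since $H^{\mathrm{odd}}(N;\Q)=0$, it follows that $z=0$, a contradiction.
\end{proof}

\section{Gluing lemma}\label{sec:gluing}

We now compute the cohomology of an arbitrary face in small degrees. Let $\Bbbk$ be $\Q$ or $\Z_p$. All cohomology in this section has coefficients in $\Bbbk$.

\begin{lemma}[Gluing lemma]\label{lem:gluing}
Let $N$ be a face of positive dimension. Suppose that all toral faces of $N$ of positive dimension and corank at least three have the $\Bbbk$--cohomology rings of their models.
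\begin{enumerate}
\item The rings $H^*(N)$ and $H^*(\bar N)$ agree in degrees at most $d-4$.
\item If $V$ is a toral face of $N$ with $k(V)=k(N)=k\in\{2,4\}$, then $H^k(N)\to H^k(V)$ is an isomorphism.
\end{enumerate}
\end{lemma}

By Corollary \ref{cor:corank3}, the hypothesis always holds for $\Bbbk=\Q$. The proof uses an elementary fact about arrangements.

\begin{lemma}\label{lem:arrangement}
Let $\Sigma$ be $\s^e$ or $\R^e$. Consider finitely many linear or affine functions on $\Sigma$, respectively, whose linear parts span the dual space, each with a multiplicity at least one. Let $\Sigma_j$ be the set of points at which the total multiplicity of the vanishing functions exceeds $j$. If $e-j\geq3$, then every local system on $\Sigma_j$ is trivial, and $H^p_c(\Sigma)\to H^p_c(\Sigma_j)$ is an isomorphism for $p\leq e-j-2$.
\end{lemma}

\begin{proof}
The hyperplanes cut $\Sigma$ into open convex cells, and $\Sigma_j$ is a closed union of cells. The remaining cells have dimension at least $e-j$. Attaching them changes neither the fundamental group nor $H^p_c$ in the stated range.
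\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:gluing}]
We use induction on the rank $r$ of $N$. If $r\leq d-3$, the claims follow from the hypothesis, (L2), and Theorem \ref{thm:Bredon}. So let $r\geq d-2\geq7$, and note that $d-4\leq r-2$.

Let $Z\subseteq N\times S$ be as in Section \ref{sec:Killing}. Let $B$ be the quotient of $Z$ obtained by collapsing $V\times\{X\}$ to a point $(V,X)$, for each $X\in S$ and each component $V$ of $N^X$. The Leray spectral sequence of $Z\to B$ is
\[E_2^{p,q}=H^p(B;\cH^q)\Longrightarrow H^{p+q}(Z).\]
The stalk of $\cH^q$ at $(V,X)$ is $H^q(V)$. The fibers over nearby points are toral faces of $V$, and the maps to nearby stalks are the restriction maps. The induction hypothesis applies to all fibers. We compute $E_2^{p,q}$ for $p+q\leq d-4$.

\emph{The row $q=0$.} The space $B$ is a union of copies $S_F$ of $S$, one for each vertex $F$. By the edge lemma, $S_F\cap S_{F'}$ is a non-empty union of great hyperspheres if $F\neq F'$. By Alexander duality, such a union has no reduced cohomology in degrees at most $r-3$. Adding one $S_F$ at a time and using Mayer--Vietoris, we find that $B$ has no reduced cohomology in degrees at most $r-2$.

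\emph{The rows $q>0$ when $N$ is spherical.} For a proper toral face $V$, the points $(V,X)$ of $B$ form the complement in $S\cap\ft_V$ of the kernels of the normal weights. This is a disjoint union of open cells of dimension $r-1-\rk V$, and these cells partition $B$. The sheaf $\cH^q$ is constant on each of them, and it is non-zero only if $q=\dim V\geq2\rk V$. Hence $E_2^{p,q}=0$ unless $p\geq r-1-q/2$. In particular, it vanishes for $p+q\leq r-2$.

\emph{The rows $q>0$ when $k(N)=2$.} Send $(V,X)$ to the ray through $(X,a_F(X))\in\fs\oplus\R$, where $F$ is any vertex of $V$. By Proposition \ref{pro:model}, this embeds $B$ in $\Sigma=\s^r$. Its image is the union of the zero sets of the functions $(X,c)\mapsto c-a_F(X)$, to which we give the multiplicities $\chi(F)$. The total multiplicity at $(V,X)$ is $\chi(V)$. By induction, $\cH^q=0$ for odd $q$, and $\cH^{2j}$ is a local system of rank one on $\Sigma_j$, extended by zero. By Lemma \ref{lem:arrangement}, $E_2^{0,2j}=\Bbbk$, and the other terms in our range vanish.

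\emph{The rows $q>0$ when $k(N)=4$.} Let $B^0\subseteq B$ be the closed set where $a_F(X)=0$. The map $(V,X)\mapsto X/|a_F(X)|$ identifies $B\setminus B^0$ with the union of the affine hyperplanes $a_F=\pm1$ in $\fs\cong\R^r$. The fibers over this set are complex or points. As in the previous case, Lemma \ref{lem:arrangement} gives $H_c^p(B\setminus B^0;\cH^{2j})=0$ for $p\leq r-j-2$. For $q>0$ and $p+q\leq r-2$, it follows that $E_2^{p,q}\cong H^p(B^0;\cH^q)$. Now $B^0$ is the union of the sets $a_F=0$ in $S=\s^{r-1}$, and the fibers over it are quaternionic or points. Applying Lemma \ref{lem:arrangement} again, we get $E_2^{0,4j}=\Bbbk$, and the other terms in our range vanish.

By the Killing field lemma, $H^i(N)$ injects into $H^i(Z)$ for $i\leq d-4$. This proves the lemma if $N$ is spherical. Otherwise, let $k=k(N)$. In our range, $H^i(N)$ vanishes unless $k$ divides $i$, and then it has dimension at most one. Since $k+1\leq d-4$ and $k\leq r-3$, we have $H^k(N)\cong H^k(Z)\cong E_2^{0,k}$. A generator $g$ of this group therefore restricts to a generator on each fiber of degree k. Its power $g^j$ is non-zero on the fibers over $\Sigma_j$, which proves (1). Every proper toral face of degree $k$ lies in a fiber of degree $k$, so (2) follows by induction.
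\end{proof}

\section{Weight and degree lemmas}\label{sec:weights}

In this section, $N$ is a face of rank at least $d-2$ that is not spherical, and $k=k(N)$. By the gluing lemma over $\Q$, the class $u$ in the proof of Proposition \ref{pro:model} extends uniquely to $u\in H^k_T(N)$. It satisfies $u_F=a_F$ if $k=2$ and $u_F=a_F^2$ if $k=4$. So far, the $a_F$ are only defined up to a common factor. We fix this factor using the faces of disconnected subgroups.

\begin{lemma}[Weight lemma]\label{lem:weight}
After rescaling the $a_F$ by a common factor, the following hold.
\begin{enumerate}
\item Two vertices $F$ and $F'$ lie in the same component of $N^{\exp X}$ if and only if $a_F(X)\equiv a_{F'}(X) \bmod \Z$ when $k=2$, and if and only if $a_F(X)\equiv\pm a_{F'}(X)\bmod\Z$ when $k=4$.
\item The weights of $N$ at each vertex are, up to sign, the model weights.
\end{enumerate}
\end{lemma}

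\begin{proof}
Write $F\sim_XF'$ if $F$ and $F'$ lie in the same component of $N^{\exp X}$. If they are distinct, the edge lemma shows that they then lie in an edge $E$ fixed by $\exp X$, and the relation persists on $X+\ft_E$. By Proposition \ref{pro:model}, $\ft_E$ is $\ker(a_F-a_{F'})$ or, if $k=4$, possibly $\ker(a_F+a_{F'})$. Hence $\{X:F\sim_XF'\}$ is a locally finite union of translates of these hyperplanes.

Let $k=2$. The relation then reads $(a_F-a_{F'})(X)\in A_{FF'}$ for a discrete, symmetric set $A_{FF'}\subseteq\R$ containing $0$. If $a_F,a_{F'},a_{F''}$ are not collinear, transitivity gives $A_{FF'}+A_{F'F''}\subseteq A_{FF''}$, and likewise for all permutations. It follows that all of these sets equal a single discrete subgroup $A$. It is non-zero, because the relation holds whenever $\exp X=1$. We rescale so that $A=\Z$.

Let $k=4$. For independent $a_F$ and $a_{F'}$, let $A^\pm_{FF'}$ be the set of $\lambda$ such that $F\sim_XF'$ on the whole hyperplane $(a_F\pm a_{F'})(X)=\lambda$. Suppose $a_F,a_{F'},a_{F''}$ are independent. Prescribe the values of $a_F-a_{F'}$ and $a_{F'}-a_{F''}$, and choose $X$ otherwise generic. This shows that $A^-_{FF'}+A^-_{F'F''}\subseteq A^-_{FF''}$. We may also change the signs of the three forms, so again all of these sets equal one group, which we rescale to $\Z$.

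Now suppose $a_F\neq0$ and $a_{F''}\in\R a_F$. Whether $F\sim_XF''$ depends only on $a_F(X)$. Choose $F'$ with $a_{F'}$ independent of $a_F$. If $a_{F''}\neq0$, arrange $a_{F'}(X)=a_F(X)$, so that $F\sim_XF''$ is equivalent to $F'\sim_XF''$. If $a_{F''}=0$, arrange $a_{F'}(X)=0$, so that it is equivalent to $F\sim_XF'$. This proves (1).

For (2), let $V_X$ be the component of $N^{\exp X}$ containing $F$. Its dimension is $\dim F$ plus twice the number of weights at $F$ that are integral on $X$. By (1), the same expression in the model weights equals
\[m(X)=\begin{cases}4(\chi(V_X)-1)&\text{if $k=4$ and $2a_F(X)\in\Z$,}\\ 2(\chi(V_X)-1)&\text{otherwise.}\end{cases}\]
The weights on a line $\R\alpha$ are determined up to sign by how many of them are integral on the hyperplane $\alpha=\lambda$, for each $\lambda\in\R$. Let $X$ be generic in such a hyperplane. Then $V_X$ lies in the toral edge $E$ through $F$ fixed by $\ker\alpha$. If $E$ is complex, then $\dim V_X=m(X)$ by (L5). This proves (2) for $k=2$. For $k=4$ and $a_F\neq0$, it proves (2) away from the line $\R a_F$.

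To treat this line, choose $F'$ with $a_{F'}$ independent of $a_F$. Take $X$ generic with $a_F(X)=a_{F'}(X)=\lambda$. Then $V_X$ contains $F$ and $F'$ and lies in a quaternionic toral face of rank two, so it is complex or quaternionic by (L5). By (L1), it is quaternionic exactly when $F$ and $F'$ are joined in $V_X$ by an edge fixed by $\ker(a_F+a_{F'})$, in addition to the one fixed by $\ker(a_F-a_{F'})$. By (1), this happens exactly when $2\lambda\in\Z$. Thus $\dim V_X=m(X)$. The weights off the line are already known, so those on the line agree as well.

Finally, let $k=4$ and $a_F=0$, and return to $V_X\subseteq E$. If $V_X$ contains another vertex, then $\dim V_X=m(X)$ by the result at that vertex. If not, then $V_X=F$ by (L5), since $F$ is quaternionic or a point. Again $\dim V_X=m(X)$.
\end{proof}

We keep this normalization from now on. The image of $u$ in $H^k(N;\R)$ is then a rational class.

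We also need a degree two class on complex faces. If $k=2$, set $w=u$. If $k=4$, each complex vertex or complex toral edge lies in a complex toral face $P$ of rank at most three that has three vertices with independent forms $a_F$. Choose the signs of the $a_F$, $F\subseteq P$, so that they agree on $\ft_P$. By (L1), a lift $w$ of a generator of $H^2(P)$ has $w_F-w_{F'}$ proportional to $a_F-a_{F'}$ for all pairs. As the $a_F$ are not collinear, we may normalize $w$ so that $w_F=a_F$. Then $u=w^2$ on $P$, since both sides are quadratic polynomials in $w$ and they agree at three vertices. In either case, on a complex vertex we write
\[w|_F=a_F+v_F,\qquad v_F\in H^2(F;\R).\]

\begin{lemma}[Degree lemma]\label{lem:degree}
Set $\delta=\left|\int_Nu^{\chi(N)-1}\right|$.
\begin{enumerate}
\item $\left|\int_Vu^{\chi(V)-1}\right|=\delta$ for every toral face $V$ of $N$ of degree $k$.
\item $\delta$ is a non-zero element of $\Z[\frac12]$. If some vertex of $N$ has odd Euler characteristic, then $\delta=1$.
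\item Let $V'\subsetneq V$ be toral faces of $N$ of degree $k$, and suppose $V$ has the mod $p$ cohomology ring of its model. If $\lambda u$ generates $H^k(V;\Z_{(p)})$, then $\lambda$ and $\delta$ are units in $\Z_{(p)}$.
\end{enumerate}
\end{lemma}

By Proposition \ref{pro:model}, every toral face of degree $k$ and rank at least three contains a pair $V'\subsetneq V$ of toral faces of degree $k$ with $\rk V\leq3$.

\begin{proof}
For a vertex $F$, let $\delta_F$ be $\int_Fv_F^{\chi(F)-1}$, $\int_Fu^{\chi(F)-1}$, or $1$, according to whether $F$ is complex, quaternionic, or a point. Given $F\subseteq V$, consider
\[y=(u-u_F)^{\chi(F)-1}\prod_{F'\subseteq V,\ F'\neq F}(u-u_{F'})^{\chi(F')}.\]
For degree reasons, $\int_Vy=\int_Vu^{\chi(V)-1}$. The class $y$ vanishes on the other vertices. On $F$, it equals the top power of $v_F$ or $u$ times the product of the model weights of $V$. The integration formula \cite{AB} and the weight lemma give $\int_Vy=\pm\delta_F$. This applies to $V=N$ as well. Hence $|\delta_F|=\delta$ for all $F$, and (1) follows.

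For (2), we may assume that no vertex is a point. We first show that each vertex $F$ has the rational Pontryagin classes of its model, in terms of $v_F$ or $u$. Choose a toral edge $E$ that contains $F$ and another vertex and has the same degree as $F$. Let $F'$ be a vertex of $E$ for which $\alpha=a_F-a_{F'}$ is longest. Let $V\subseteq E$ be the component of $N^{\exp X}$ through $F$, for $X$ generic with $\alpha(X)=1$. By the weight lemma, $V$ contains $F'$, and its only weight at $F$ is $\pm\alpha$. By (L5), $V$ has the same degree as $F$.

The equivariant Thom class of $F$ in $V$ vanishes on the other vertices $G$ of $V$. By its degree, it is a multiple of $\prod_G(w-a_G)^{\chi(G)}$ in the complex case and of $\prod_G(u-a_G^2)^{\chi(G)}$ in the quaternionic case. As there is only one weight, this determines the Chern classes of the normal bundle of $F$ in $V$. They are the same as in the linear action.

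Let $s_j$ be the characteristic class given by the sum of the $(2j)$--th powers of the Chern roots. For the linear action, it is given by
\[\sum_G\chi(G)(w-a_G)^{2j}\qquad\text{or}\qquad\sum_G\chi(G)\bigl((w-a_G)^{2j}+(w+a_G)^{2j}\bigr)-(2w)^{2j},\]
where the sums run over all vertices of $V$, and $w^2=u$ in the second case. Subtract this from the equivariant class $s_j(V)$. The result is a polynomial $Q$ in $w$ of degree at most $2j$, with coefficients in $H^*(BT)$. By the weight lemma, $Q(a_{F'})=0$. By the previous paragraph, $Q$ restricts on $F$ to $c(w-a_F)^{2j}$, where $c\in\R$ measures the deviation of $s_j(F)$ from its value in the model. If $4j\leq\dim F$, then $H^*_T(F)$ has no relation in this degree, so $Q=c(w-a_F)^{2j}$ as polynomials. Evaluating at $a_{F'}$ gives $c=0$, as claimed.

If $\chi(F)$ is odd, the signature theorem now gives $\delta_F=\sigma(F)=\pm1$.

In general, let $p$ be an odd prime. Take a complex toral edge with at least two vertices, and let $F$ and $F'$ be the two that are farthest apart. Label them so that $\chi(F)/\chi(F')\in\Z_{(p)}$. The face $V$ above then has only these two vertices, so the normal bundle of $F$ in $V$ has first Chern class $z=\pm\chi(F')v_F$. By a theorem of Borel and Hirzebruch \cite[\S25]{BH}, valid for all closed oriented manifolds, the polynomial $x\mapsto\int_Fe^{xz}\hat A(F)$ maps $\Z$ into $\Z[\frac12]$. It therefore maps $\Z_{(p)}$ into $\Z_{(p)}$. In particular,
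\[\int_Fe^{\chi(F)v_F/2}\hat A(F)=\delta_F\cdot\mathrm{Td}\bigl(\CP^{\chi(F)-1}\bigr)=\delta_F\]
lies in $\Z_{(p)}$. This proves (2).

For (3), $\lambda u$ also generates $H^k(V';\Z_{(p)})$ by Theorem \ref{thm:Bredon}. By (1), both $\lambda^{\chi(V)-1}\delta$ and $\lambda^{\chi(V')-1}\delta$ are units. The exponents differ, so $\lambda$ and $\delta$ are units.
\end{proof}

\section{Torsion in fixed-point components}\label{sec:torsion}

We now verify the hypothesis of the gluing lemma with mod $p$ coefficients.

\begin{proposition}\label{pro:modp}
Let $p$ be a prime. If $p=2$, assume that $\chi(M)$ is odd or equal to two. Then every toral face of $M$ of positive dimension and corank at least three has the mod $p$ cohomology ring of its model.
\end{proposition}

\begin{proof}
By Theorem \ref{thm:Bredon}, it suffices to consider a toral face $F$ of corank exactly three. Its dimension $f$ is at least $12$. Apply Theorem \ref{thm:splitting} to the action of $T_F^0$ on the normal space, and let $N$ be the component of $M^H$ containing $F$. The normal bundle of $F$ in $N$ is a sum of two complex bundles, on which the two circle factors of $T_F^0/H$ act by scalar multiplication. The fixed-point components of these circles through $F$ meet transversely along $F$. Let $W$ be the one of smaller dimension, and let $C$ be the circle that acts non-trivially on it. Then $W$ is a face of rank $d-2$, and $C$ fixes $F$ and acts freely on its unit normal bundle in $W$. By the connectedness lemma, $F\to W$ is $f$--connected.

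Hence, with any coefficients, $H^i_C(W)\to H^i_C(F)$ is bijective for $i<f$ and injective for $i=f$. For $z\in H^i(F)$ with $i<f$, let $\tilde z\in H^i_C(W)$ be the extension of $z\otimes1$. Let $t$ generate $H^2(BC;\Z)$. Note that $F$ is a component of $W^{\Z_p}$, and set $U=W^{\Z_p}\setminus F$. We claim:
\begin{itemize}
\item[$(*)$] If $z\in H^j(F;\Z_p)$ is non-zero and $0<j<f$, then $\tilde z$ has non-zero image in $H^*_{\Z_p}(U;\Z_p)[t^{-1}]$.
\end{itemize}
Indeed, choose $z'$ with $\int_Fzz'=1$. If the image were zero, localization would give $\int_W\tilde z\tilde z'=\int_Fzz'/e\neq0$, where $e$ is the equivariant Euler class of $F$ in $W$. This is impossible, because $\tilde z\tilde z'$ has degree $f<\dim W$.

If $\chi(W)=2$, then $F$ contains all vertices of $W$, so $U$ is empty. By $(*)$, $F$ is a mod $p$ sphere. This covers the case $\chi(M)=2$.

Otherwise, let $k=k(W)$, and take $u$ and $\delta$ as in Section \ref{sec:weights}, applied to $W$. Since $b_2(F)=b_2(W)$, the gluing lemma over $\Q$ shows that $k(F)=k$. Put $h=f/k\geq3$. Restrict $u$ to $H^k_C(W)$, subtracting a constant if $k=2$, so that it vanishes at the points of $F$. It is then the extension of a class $\bar u\in H^k(F;\R)$. Let $G\subseteq F$ and $G'\subseteq W\setminus F$ be vertices. Such a $G'$ exists, since $\chi(W)>\chi(F)$. By the weight lemma, $a_G-a_{G'}$ is a weight normal to $F$, so it restricts to $\pm t$ on $C$. Hence $u$ takes the value $\pm t^{k/2}$ at every vertex of $W$ outside $F$.

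Let $\lambda_i>0$ be such that $\lambda_i\bar u^i$ generates the image of $H^{ki}(F;\Z)$ in $H^{ki}(F;\R)$. For $i<h$, extend an integral class with this image to $W$ and evaluate it at $G'$. This shows that $\lambda_i\in\Z$. Poincar\'e duality and Lemma \ref{lem:degree}(1) give
\[\lambda_1\lambda_{h-1}\delta=1 .\]

Assume for the moment that $\delta\in\Z_{(p)}$. Then $p$ does not divide $\lambda_1$. Let $y\in H^k(F;\Z_p)$ be the reduction of an integral class with real image $\lambda_1\bar u$. Each component of $U$ contains a vertex, so $\tilde y$ is invertible in $H^*_{\Z_p}(U;\Z_p)[t^{-1}]$. In particular, $y\neq0$. Suppose $z\in H^j(F;\Z_p)$ satisfies $yz=0$, where $0<j\leq f-k$. Then $\tilde y\tilde z=0$, so $z=0$ by $(*)$. Thus multiplication by $y$ is injective on $H^j(F;\Z_p)$ for $0\leq j\leq f-k$, and it is bijective by duality. As $H^1(F;\Z_p)=0$, this periodicity and duality imply that $H^{\mathrm{odd}}(F;\Z_p)=0$. The total mod $p$ Betti number is therefore $\chi(F)=h+1$, and $H^*(F;\Z_p)=\Z_p[y]/(y^{h+1})$.

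It remains to show that $\delta\in\Z_{(p)}$. For odd $p$, this is Lemma \ref{lem:degree}(2). Let $p=2$ and let $\chi(M)$ be odd. Then $M$ has a vertex $G_0$ with odd Euler characteristic. If $G_0\subseteq F$, then $\delta=1$, and the proposition holds for $F$. Every toral face of $M$ of rank at most three lies with $G_0$ in a toral face of corank three. By Theorem \ref{thm:Bredon}, it therefore has the mod $2$ cohomology ring of its model. For general $F$, apply Lemma \ref{lem:degree}(3) to two such faces $V'\subsetneq V$ in $F$ to conclude that $\delta$ is a unit in $\Z_{(2)}$.
\end{proof}

The prime $2$ is special only because of the denominators allowed by Lemma \ref{lem:degree}(2).

\section{Even dimensions}\label{sec:even}

\begin{theorem}\label{thm:even}
Let $M^n$ be a closed, simply connected, even-dimensional Riemannian manifold with positive sectional curvature and $T^d$ symmetry, where $d\geq 9$. There exists $\bar M\in\{\s^n,\CP^{n/2},\HP^{n/4}\}$ with $\chi(M)=\chi(\bar M)$ such that the following hold, where $\Lambda=\Z$ if $\bar M=\s^n$ or $\chi(\bar M)$ is odd, and $\Lambda=\Z[\frac12]$ otherwise.
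\begin{enumerate}
\item There is an injective ring homomorphism $H^*(\bar M;\Lambda)\to H^*(M;\Lambda)$ that is bijective in degrees $i\leq d-4$ and $i\geq n-d+4$.
\item $\pi_i(M)\otimes\Lambda\cong\pi_i(\bar M)\otimes\Lambda$ for $i\leq d-5$.
\item Every fixed-point component of a subtorus of rank at least three has the $\Lambda$--cohomology ring of a sphere or a complex or quaternionic projective space.
\end{enumerate}
\end{theorem}

\begin{proof}
Let $\bar M$ be the model of $M$, which exists by Corollary \ref{cor:corank3}. Proposition \ref{pro:modp} applies to every prime $p$ that is not invertible in $\Lambda$. Together with the universal coefficient theorem, it gives (3). It also shows that the gluing lemma applies to $M$ over $\Q$ and over $\Z_p$ for these primes. Hence $H_i(M;\Lambda)\cong H_i(\bar M;\Lambda)$ for $i\leq d-4$. If $\bar M=\s^n$, then (1) and (2) follow from Poincar\'e duality and the Hurewicz theorem.

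Otherwise, let $k=k(M)$, and let $g=\lambda u$ generate $H^k(M;\Lambda)$. By Lemma \ref{lem:gluing}(2), $g$ restricts to a generator on each toral face of degree $k$. By Lemma \ref{lem:degree}(3), $\lambda$ and $\delta$ are units in $\Lambda$. Therefore $g^{n/k}$ generates $H^n(M;\Lambda)$, and each $g^j$ with $j\leq n/k$ spans a direct summand. By Poincar\'e duality, this proves (1).

For (2), we may localize $M$ at $\Lambda$. If $k=2$, the map $M\to K(\Lambda,2)$ given by $g$ is a homology isomorphism through degree $d-4$, and (2) follows from Whitehead's theorem. If $k=4$, then $M$ is $3$--connected, and a generator of $\pi_4(M)$ gives a map $\s^3\to\Omega M$. The Serre spectral sequence of the path fibration shows that it is a $\Lambda$--homology isomorphism through degree $d-5$. Hence $\pi_i(M)\cong\pi_{i-1}(\s^3)\otimes\Lambda\cong\pi_i(\HP^{n/4})\otimes\Lambda$ for $2\leq i\leq d-5$.
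\end{proof}

\begin{corollary}\label{cor:even}
If in addition $H^{\mathrm{odd}}(M;\Z)=0$, then $H^*(M;\Lambda)\cong H^*(\bar M;\Lambda)$. When $\Lambda=\Z$, it follows that $M$ is homeomorphic to $\s^n$, homotopy equivalent to $\CP^{n/2}$, or an integral cohomology $\HP^{n/4}$.
\end{corollary}

\begin{proof}
By Poincar\'e duality, $H^*(M;\Z)$ is torsion-free. Its rank is $\chi(M)=\chi(\bar M)$, and the image of $H^*(\bar M;\Lambda)$ is a direct summand of $H^*(M;\Lambda)$ of the same rank. The second claim follows from the generalized Poincar\'e conjecture and Whitehead's theorem.
\end{proof}

\section{Odd dimensions}\label{sec:odd}

\begin{theorem}\label{thm:odd}
If $M$ is a closed, connected, odd-dimensional Riemannian manifold with positive sectional curvature and $T^d$ symmetry, then $b_i(M)=0$ for $0<i\leq d-5$.
\end{theorem}

\begin{proof}
We may assume $d\geq6$. The manifold $M$ is orientable by Synge's theorem. We use rational coefficients and consider only toral faces of $M$. They have odd dimension, so those of corank at least three are rational spheres by Lemma \ref{lem:corank}. In such a face, the fixed-point set of any subtorus is connected or empty.

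We first show that the same is true in $M$. By \cite{Sug}, every face contains a face of rank at most one. Call two faces $F$ and $F'$ of rank at most one \emph{linked} if they lie in the same fixed-point component of $(T_F\cap T_{F'})^0$. If $F$ is linked to $F'$ and $F'$ to $F''$, then all three lie in a face of rank at most three. This face is a rational sphere, so $F$ is linked to $F''$. In a face of rank at least four, the union of the proper faces is connected by the Killing field lemma. By induction on the rank, any two faces of rank at most one are linked. Hence the fixed-point set of each subtorus in $M$ is connected or empty.

We now prove by induction on the rank $r$ that every face $N$ has the cohomology of a sphere of dimension $\dim N$ in degrees at most $d-5$. We may assume $r\geq d-2$. Let $B\subseteq S$ be the image of the projection $Z\to S$. Its fibers are connected. The set $B$ is either $S$ or a non-empty union of great hyperspheres, so it has no reduced cohomology in degrees at most $r-3$.

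As in the spherical case of the gluing lemma, a face $V$ occurs as the fiber over a union of open cells of dimension $r-1-\rk V$. For $0<q\leq d-5$, it contributes to $\cH^q$ only if $q=\dim V$. Since $\dim V\geq2\rk V-1$ by \cite{GS}, these contributions to the Leray spectral sequence lie in total degree at least $r-1$. Thus $H^i(Z)=0$ for $0<i\leq d-5$, and the Killing field lemma completes the induction.
\end{proof}

\begin{thebibliography}{KWW2}

\bibitem[AK]{AK} M.~Amann and L.~Kennard, \emph{Positive curvature and torus symmetry in small dimensions, I -- Dimensions 10, 12, 14, and 16}, arXiv:1512.01302.

\bibitem[AB]{AB} M.~F.~Atiyah and R.~Bott, \emph{The moment map and equivariant cohomology}, Topology 23 (1984), 1--28.

\bibitem[Ber]{Ber} M.~Berger, \emph{Trois remarques sur les vari\'et\'es riemanniennes \`a courbure positive}, C. R. Acad. Sci. Paris S\'er. A-B 263 (1966), A76--A78.

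\bibitem[BH]{BH} A.~Borel and F.~Hirzebruch, \emph{Characteristic classes and homogeneous spaces, II}, Amer. J. Math. 81 (1959), 315--382.

\bibitem[Bre]{Bre} G.~E.~Bredon, \emph{Introduction to compact transformation groups}, Academic Press, 1972.

\bibitem[DW]{DW} A.~Dessai and B.~Wilking, \emph{Torus actions on homotopy complex projective spaces}, Math. Z. 247 (2004), 505--511.

\bibitem[FR]{FR} F.~Fang and X.~Rong, \emph{Positive pinching, volume and second Betti number}, Geom. Funct. Anal. 9 (1999), 641--674.

\bibitem[GS]{GS} K.~Grove and C.~Searle, \emph{Positively curved manifolds with maximal symmetry-rank}, J. Pure Appl. Algebra 91 (1994), 137--142.

\bibitem[Hsi]{Hsi} W.-Y.~Hsiang, \emph{Cohomology theory of topological transformation groups}, Springer, 1975.

\bibitem[HS]{HS} W.-Y.~Hsiang and J.~C.~Su, \emph{On the geometric weight system of topological actions on cohomology quaternionic projective spaces}, Invent. Math. 28 (1975), 107--127.

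\bibitem[Ken]{Ken} L.~Kennard, \emph{Positively curved metrics on symmetric spaces with large symmetry rank}, arXiv:1209.4627.

\bibitem[KWW1]{KWW1} L.~Kennard, M.~Wiemeler, and B.~Wilking, \emph{Splitting of torus representations and applications in the Grove symmetry program}, arXiv:2106.14723.

\bibitem[KWW2]{KWW2} L.~Kennard, M.~Wiemeler, and B.~Wilking, \emph{Positive curvature, torus symmetry, and matroids}, arXiv:2212.08152.

\bibitem[KW]{KW} A.~M.~Krishnan and M.~Wiemeler, \emph{Positively curved $10$-manifolds with $T^3$-symmetry}, arXiv:2310.12689.

\bibitem[Nie]{Nie} J.~Nienhaus, \emph{An improved four-periodicity theorem and a conjecture of Hopf with symmetry}, arXiv:2211.13151.

\bibitem[NW]{NW} J.~Nienhaus and D.~Wulle, \emph{The Hopf conjecture with $T^3$-symmetry}, arXiv:2610.22173.

\bibitem[Pet]{Pet} T.~Petrie, \emph{Smooth $S^1$ actions on homotopy complex projective spaces and related topics}, Bull. Amer. Math. Soc. 78 (1972), 105--153.

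\bibitem[PT]{PT} A.~Petrunin and W.~Tuschmann, \emph{Diffeomorphism finiteness, positive pinching, and second homotopy}, Geom. Funct. Anal. 9 (1999), 736--774.

\bibitem[Som]{Som} A.~J.~Sommese, \emph{Submanifolds of abelian varieties}, Math. Ann. 233 (1978), 229--256.

\bibitem[Sug]{Sug} K.~Sugahara, \emph{The isometry group and the diameter of a Riemannian manifold with positive curvature}, Math. Japon. 27 (1982), 631--634.

\bibitem[Wil]{Wil} B.~Wilking, \emph{Torus actions on manifolds of positive sectional curvature}, Acta Math. 191 (2003), 259--297.

\end{thebibliography}

\end{document}
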